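# A Polynomial Lower Bound for Distributed Summation Over Time-Varying Graphs of Constant Diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we show that exact summation over a time-varying undirected network can take polynomially many rounds even when flooding takes only a constant number. For every $\gamma\in(0,1]$, a protocol with messages of $n^{1-\gamma}$ bits needs $n^{\Omega(\gamma)}$ rounds to add $n$ input bits, or to count the nodes, on always-connected networks of dynamic diameter at most 15. The bound holds for all randomized protocols against an oblivious adversary, with unique identifiers, a known diameter bound and unlimited memory. It follows that no average consensus method with short messages converges linearly at a rate determined by the diameter. The same bound holds for static directed networks in which nodes know their out-degrees. The proof shows that a protocol with little communication would yield an approximately conserved flow, and that such a flow cannot be drained from a random three-dimensional network.

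## 1 Introduction

Sensor networks, robot teams and decentralized training all rely on one primitive [1]. Each of $n$ agents holds a private value $x_i$, and by exchanging messages with their neighbors the agents must compute

$$
s=\sum_{i=1}^n x_i. \tag{1}
$$

Counting and average consensus are instances of (1). Every protocol needs about $D$ rounds, where the *dynamic diameter* $D$ is the worst-case time for a flood to reach all nodes. On a static undirected graph, a spanning tree attains $O(D)$ with short messages. We ask whether $\mathrm{poly}(D,\log n)$ rounds suffice when the graph changes. Below, we review earlier work on undirected networks and then turn to directed ones.

Kuhn, Lynch and Oshman [2] introduced $\tau$-interval connected networks, in which every $\tau$ consecutive graphs share a connected spanning subgraph, called a backbone. They count the nodes in $O(n+n^2/\tau)$ rounds with $O(\log n)$-bit messages. Linear iterations reach accuracy $\epsilon$ in $O(n^2\log(1/\epsilon))$ rounds [3]. Sampling [4] reaches relative accuracy $\epsilon$ with $O(\epsilon^{-2})$ floods, which is too slow for an exact answer. Jahja and Yu [5] count in $O(D_b^3\log^2 n)$ rounds, where $D_b$ bounds the backbone diameter, provided that $\tau$ is at least a large constant times $D_b^2\log^2 n$. Hou et al. [6] later obtained running times without an $\Omega(n)$ term for constant $\tau$.

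The known lower bounds restrict the protocol or weaken the model. They concern token forwarding [7], memoryless iterations [8], anonymous nodes [9], unknown diameter [10], or crash failures [11]. To our knowledge, no superlogarithmic lower bound was known for general protocols on undirected networks with identifiers and a known constant diameter.

For static directed networks of diameter 2, Kuhn and Oshman [12] proved that counting with $b$-bit messages takes $\Omega(n/b)$ rounds. Their nodes do not know how many others hear them. A node that does know this can split its value among its links without creating or losing any of it, as in push-sum [13]. Without out-degrees, methods based on row-stochastic weights have each node send an additional $n$-dimensional vector [14, 15].

*Contributions:* We answer the question above in the negative. With messages of at most $n^{1-\gamma}$ bits, even the parity of (1) requires more than $n^{\gamma/2000}$ rounds on $\tau$-interval connected networks with $D,D_b\le 15\tau$ (Theorem 2). This holds for every $\tau\le n^{\gamma/2000}$, and in particular for $\tau=1$. The range of message sizes is nearly the largest possible, since $2n$-bit messages allow the table of all input bits to be flooded in $D$ rounds. We deduce the same bound for counting, a bound polynomial in $1/\epsilon$ for average consensus, and the same bound for directed networks with known out-degrees. We have not tried to optimize the exponent.

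*Notation:* We write $|\cdot|$ for modulus, Euclidean length and cardinality, and $\|\cdot\|$ for a Hilbert space norm. The distance from $u$ to the nearest integer is $\|u\|_{\mathbb T}$. Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ are absolute.

## 2 Design, Comparison and Analysis of the Hard Networks

The nodes are $1,\dots,n$, and $G_t$ is the communication graph in round $t$. We work under the following assumptions.

**Assumption 1.** The graphs $G_1,G_2,\dots$ are undirected and are chosen independently of the protocol's random bits.

**Assumption 2.** Every $\tau$ consecutive graphs share a connected spanning subgraph of diameter at most $15\tau$. A flood started at any node in any round reaches all nodes within $15\tau$ rounds.

**Assumption 3.** In each round, a node first learns who its neighbors are, and then sends each of them a message of at most $b$ bits. Nodes know $n$, $\tau$ and their identifiers. They share random bits and have unlimited memory and computing power.

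**Remark 1.** The broadcast model of [2, 5], in which a node sends one message before learning its neighbors, is weaker than Assumption 3. Our bounds therefore apply to it.

### 2.1 The Construction

Let $T$ be a large integer, which will be the number of rounds, and let $\tau\le T$. Set

$$
W=T^4,\qquad Q=T^6,\qquad \Lambda=\{-Q,\dots,Q\}^3,\qquad N=|\Lambda|,\qquad \Delta=9Q^2N .
$$

A *gadget* has layers $V_0,\dots,V_T$. The layer $V_0$ is a single node, the *source*, located at $0\in\mathbb Z^3$. Every other layer has one node at each point of $\Lambda$. We write $z(p)$ for the location of $p$. Each node $p$ has outgoing *ports* $(p,1),\dots,(p,\Delta)$, and the source holds a bit $x$.

**Definition 1 (wiring).** Choose independently a uniform $J_p\in\{1,\dots,\Delta\}$ for each node and a standard Gaussian vector $Z_{p,j}\in\mathbb R^3$ for each port. Let $s_{p,j}$ be $WZ_{p,j}$ rounded to the nearest lattice point. For $p\in V_t$, the port $(p,j)$ *enters* the node of $V_{t+1}$ located at $z(p)+s_{p,j}$, provided that $t<T$, $j\ne J_p$ and this point lies in $\Lambda$. Otherwise the port is an *exit*.

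Every node has at least one exit.

**Definition 2 (view).** A node is an *ancestor* of $p$ if a sequence of ports leads from it to $p$. The bit $x$ is *visible* at $p$ if $p\notin V_T$ and the source is $p$ or an ancestor of $p$. The *view* of $p$ lists the ports that enter $p$ or an ancestor of $p$, with the nodes they enter. It also contains $x$ if $x$ is visible at $p$.

The exits are shared among three *collectors* $\mathsf P,\mathsf B,\mathsf C$.

**Definition 3 (test).** Let $A=(N+1)\Delta$. A *test* is a tuple $\iota=(q,\kappa,a,\beta)$, where $q$ is a gadget node, $\kappa,\beta\in\{0,1\}$ and $a\in\{0,\dots,A\}$. It modifies a wiring as follows.

1. If $\kappa=0$, let $S$ list the ports of $q$. If $\kappa=1$, let $S$ list the ports entering $q$, followed by the ports of $q$. In both cases a fixed order is used, and $|S|\le A$.
2. Turn every port in $S$ into an exit.
3. Give the first $\min\{a,|S|\}$ ports of $S$ to $\mathsf B$. If $\beta=1$ and $a<|S|$, give the next one to $\mathsf C$. Give all other exits to $\mathsf P$.

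The view $y_{\mathsf s}$ of a collector $\mathsf s$ is the set of its exits, each with the view of its node in the modified wiring.

An *instance* consists of a random wiring, a uniform test and a uniform bit $x$, all independent. Let $\mu$ be the law of $(x,y_{\mathsf P},y_{\mathsf B},y_{\mathsf C})$, let $K$ be the number of tests, and let $d$ be the size of the support of $\mu$. A gadget has $\Theta(T^{49})$ ports, so

$$
K=\Theta(T^{67}),\qquad \ln d=O(T^{50}). \tag{2}
$$

**Definition 4 (classes).** Take $m$ independent instances, with bits $x_1,\dots,x_m$, and two further collectors $\mathsf B',\mathsf C'$. Give each instance an independent uniform *class* in $\{0,\mathsf B,\mathsf C\}$.

- In class $0$, the exits are assigned as in Definition 3.
- In class $\mathsf B$, the exits of $\mathsf P$ and $\mathsf C$ go to $\mathsf B'$ instead.
- In class $\mathsf C$, the exits of $\mathsf P$ and $\mathsf B$ go to $\mathsf C'$ instead.

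The *input* of a collector is the $m$-tuple of its views.

**Definition 5 (network).** The *core nodes* are a hub, the five collectors and the nodes of the $m$ gadgets. The hub is node 1 and is permanently adjacent to the collectors. There is a *link* from the hub to each gadget node. Each port is also a link, from its node to the node it enters or to the collector that receives it.

Put $\ell=2\tau+1$. A link from a *tail* $u$ to a *head* $v$ is realized by *bridges* numbered $k=0,\dots,\lfloor T/\tau\rfloor$. Bridge $k$ is a permanent path $w_1,\dots,w_\ell$ of new nodes, attached as follows:

- the edge $\{u,w_1\}$ is present in rounds $t\le(k+2)\tau$;
- the edge $\{w_\ell,v\}$ is present in rounds $t>k\tau$.

The identifiers of the bridge nodes of a port depend on the port but not on its head. Any remaining nodes are permanent leaves of the hub. From round $T+1$ on, the graph is complete.

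The source of gadget $i$ has input $x_i$, and all other nodes have input 0. For Section 4, we also allow permanent leaves at source $i$ whose identifiers and inputs are determined by $x_i$.

Each gadget, with its bridges, uses $O(T^{50})$ nodes.

### 2.2 Related Results

Table 1 compares our bounds with the closest earlier ones.

| Network | Message bits | Rounds for an exact sum or count | Reference |
|---|---|---|---|
| Static undirected | $O(\log n)$ | $O(D)$ | spanning tree |
| $\tau$-interval connected | $O(\log n)$ | $O(n+n^2/\tau)$ | [2] |
| Same, with $\tau\gtrsim D_b^2\log^2 n$ | $O(\log n)$ | $O(D_b^3\log^2 n)$ | [5] |
| Same, with $D,D_b\le15\tau$ | $n^{1-\gamma}$ | more than $n^{\gamma/2000}$ | Theorem 2 |
| Static directed, $D=2$, unknown out-degrees | $b$ | $\Omega(n/b)$ | [12] |
| Static directed, $D\le5$, known out-degrees | $n^{1-\gamma}$ | more than $n^{\gamma/2000}$ | Corollary 3 |

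*Table 1: Upper and lower bounds for summation and counting.*

We use several ideas from earlier work. Removing an edge just before unwanted information crosses it is the device behind the simulations in [10, 11], and our bridges are a version of it. The quantity $\mathrm{sw}$ in Section 3 is the acceptance probability of the product test analyzed by Harrow and Montanaro [16]. It is also the fourth power of the swap norm of Bhangale, Khot, Liu and Minzer [17], who used it to reduce three-wise correlations to product functions. We follow that approach. Their inverse theorem is too weak for exponentially small correlations and large alphabets, so Lemma 5 proves the estimate we need. Its proof increases the swap norm step by step, as in [17], by conditioning on single coordinates, in the spirit of [18].

### 2.3 Conserved-Flow Motivation

This subsection is informal and is not used in the proofs. The collectors can send the hub only a few bits in total. Their natural strategy is to give each exit a weight and report the sum of the weights. The classes of Definition 4 force them, in effect, to use a strategy of this kind.

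The tests then force the weights to be conserved at every gadget node, and all the weight must leave the gadget before layer $T$. However, a node chooses its weights without knowing where its ports lead. The first moment of the remaining weight therefore moves like an isotropic martingale in $\mathbb R^3$. Such a martingale is transient and is unlikely to reach zero.

## 3 Main Results

In this section, we prove the lower bound. We first reduce a protocol to a communication problem among the collectors. We then analyze one gadget, and finally pass to $m$ gadgets.

**Lemma 1.** *The network of Definition 5 satisfies Assumption 2.*

*Proof.* Consider $\tau$ consecutive rounds. Rounds after $T$ impose no constraint, and the others lie in $\{k\tau+1,\dots,(k+2)\tau\}$ for some $k\le\lfloor T/\tau\rfloor$. In these rounds, bridge $k$ of every link is attached at both ends, later bridges stay attached to their tails, and earlier bridges stay attached to their heads. In the common subgraph, every core node is within distance $\ell+1$ of the hub, and every node is within distance $\ell$ of a core node. The diameter is at most $4\ell+2\le15\tau$.

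Every bridge is attached at one end or both in every round. So a flood reaches some core node within $\ell$ rounds, and it reaches all nodes within $\ell$ rounds after reaching all core nodes. Starting in round $t$, it crosses a link in $\ell+1$ rounds through the bridge with $k\tau<t\le(k+1)\tau$. From a gadget node it passes through an exit to a collector, then to the hub, and then to all core nodes. The total is at most $4\ell+3\le 15\tau$. ∎

The *transcript* is the sequence of messages that the collectors send to the hub in rounds $1,\dots,T$. It takes at most $2^{5(b+1)T}$ values.

**Lemma 2.** *Fix the protocol's random bits. The transcript determines the state of the hub after round $T$. The indicator that the transcript has a given value is a product of five $\{0,1\}$-valued functions, each depending on the input of one collector.*

*Proof.* Consider bridge $k$ of a link. The messages of $w_\ell$ before round $k\tau+1$ do not depend on the identity or the messages of the head. By induction, the same holds for $w_{\ell-i}$ before round $k\tau+1+i$. For $w_1$, this covers all rounds up to $(k+2)\tau$. Hence the messages that a tail receives from its own bridges are determined by its own earlier messages.

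It follows that the earlier transcript determines the hub's messages in each round, and the full transcript determines its final state.

Given the hub's messages, induction over the layers shows that the messages of a gadget node $p\notin V_T$ are determined by its view. For $p\in V_T$, information about the bit must cross $T$ links, so it cannot affect any message that $p$ sends in rounds $1,\dots,T$. These messages are again determined by the view.

Thus each collector's next message to the hub is a function of its input and the earlier transcript. The five functions in the statement indicate that the respective collectors behave consistently with the given transcript. ∎

Next, we study flows in one random wiring. Let $\mathcal F_t$ be generated by the variables $J_p$ and $Z_{p,j}$ of the nodes in layers before $t$. Put

$$
\eta=\frac1{4N\Delta},\qquad \rho_*=\frac{\eta}{4\Delta},\qquad \xi=\frac{\rho_*}{2QN}=\Theta(T^{-102}).
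$$

**Definition 6.** A *flow* assigns to each port a random weight $r(p,j)\in(-\frac12,\frac12]$. The weights of layer $t$ must be $\mathcal F_t$-measurable, and $r(p,j)=0$ whenever $x$ is not visible at $p$. Let $\mathrm{out}(q)$ be the real sum of the weights of the ports of $q$, and let $\mathrm{in}(q)$ be that of the ports entering $q$. The flow is *balanced* on a wiring if

$$
\|\mathrm{out}(\text{source})-\tfrac12\|_{\mathbb T}\le\xi,\qquad \|\mathrm{out}(q)-\mathrm{in}(q)\|_{\mathbb T}\le\xi\quad\text{for every other node } q .
$$

**Lemma 3.** *For all sufficiently large $T$, every flow is balanced with probability less than $1/2$.*

*Proof.* For $0\le t\le T$, with sums and maxima over the ports of layer $t$, define

$$
\omega_t=\max|r(p,j)|,\quad \rho_t^2=\sum r(p,j)^2,\quad M_t=\sum r(p,j)z(p),\quad Y_t=M_t+W\sum r(p,j)Z_{p,j}.
$$

Given $\mathcal F_t$, the vector $Y_t$ is Gaussian with mean $M_t$ and covariance $W^2\rho_t^2I$. Also, $\omega_T=0$ and $M_T=0$. We first exclude three kinds of unlikely events.

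*(a) Long steps.* Let $\mathcal G$ be the event that all coordinates of all $Z_{p,j}$ are at most $T/2$ in absolute value. It has probability $1-o(1)$. On $\mathcal G$, every step has coordinates at most $T^5$ in absolute value. So if $x$ is visible at $p$, the only exit of $p$ is $(p,J_p)$. Hence, on $\mathcal G$ and for $t<T$,

$$
\sum_{q\in V_{t+1}}\mathrm{in}(q)z(q)=Y_t+E_t, \tag{3}
$$

where

$$
E_t=\sum_{p\in V_t,\,j}r(p,j)(s_{p,j}-WZ_{p,j})-\sum_{p\in V_t}r(p,J_p)\bigl(z(p)+s_{p,J_p}\bigr).
$$

*(b) Large errors.* Condition on $\mathcal F_t$. The rounding errors are independent, have mean zero and have length at most 1. So the first sum in $E_t$ has expected length at most $\rho_t$. The second has expected length at most

$$
\frac{3Q}{\Delta}\sum|r(p,j)|\le 3Q\sqrt{N/\Delta}\,\rho_t=\rho_t .
$$

If $\rho_t>0$, Markov's inequality gives $\Pr[|E_t|>W\rho_t/T^2]\le2/T^2$, and the bound on the Gaussian density gives $\Pr[|Y_t|<W\rho_t/T]\le 1/T^3$. If $\rho_t=0$, then $E_t=0$. Thus, with probability at least $1-3/T$,

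$$
|E_t|\le|Y_t|/T\qquad\text{for all }t<T. \tag{4}
$$

*(c) Sudden cancellation.* Suppose that $\omega_t>\eta$, and pick, as a function of $\mathcal F_t$, a port $(p,j)$ of layer $t$ with $|r(p,j)|>\eta$. Condition also on all random variables of layer $t$ except $Z_{p,j}$. Let $f(q)$ be the total weight of the other ports entering $q$.

Suppose that the port enters $q_0$ and that $\|\mathrm{in}(q)\|_{\mathbb T}\le\eta/2$ for all $q\in V_{t+1}$. Then $q_0$ must be the unique node with $\|f(q_0)\|_{\mathbb T}>\eta/2$. The port enters any prescribed node with probability at most $W^{-3}$. On $\mathcal G$, it is an exit only if $J_p=j$, which has probability $1/\Delta$. So, apart from the complement of $\mathcal G$ and an event of probability at most $T(W^{-3}+\Delta^{-1})$, for all $t<T$,

$$
\omega_t>\eta\ \Longrightarrow\ \|\mathrm{in}(q)\|_{\mathbb T}>\eta/2\ \text{ for some }q\in V_{t+1}. \tag{5}
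$$

Now suppose that the flow is balanced and that $\mathcal G$, (4) and (5) hold. The condition at the source gives $\omega_0\ge1/(4\Delta)>\eta$. Let $u-1$ be the last index $t$ with $\omega_t>\eta$. By (5), some $q\in V_u$ has $\|\mathrm{out}(q)\|_{\mathbb T}>\eta/2-\xi\ge\eta/4$. Therefore $\rho_u\ge\omega_u>\rho_*$, and in particular $u<T$.

For $u\le t<T$ and $q\in V_{t+1}$, both $|\mathrm{in}(q)|$ and $|\mathrm{out}(q)|$ are at most $N\Delta\eta=1/4$. Hence $|\mathrm{out}(q)-\mathrm{in}(q)|\le\xi$ as real numbers. Since $2QN\xi=\rho_*$, (3) and (4) give

$$
|M_{t+1}|\ge(1-1/T)|Y_t|-\rho_* .
$$

So $|Y_t|\ge T\rho_*$ implies the event $\mathcal A_t=\{|M_{t+1}|\ge(1-2/T)|Y_t|\}$. As $M_T=0$, there is a first $t\in\{u,\dots,T-1\}$ with $|Y_t|<T\rho_*$, and $\mathcal A_u,\dots,\mathcal A_{t-1}$ all hold.

It remains to show that this is unlikely. Fix $u$, and for $u\le t<T$ define

$$
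X_t=\frac{(1-2/T)^{t-u}}{|Y_t|}\quad\text{on }\{\rho_u>\rho_*\}\cap\mathcal A_u\cap\dots\cap\mathcal A_{t-1},
$$

with $X_t=0$ elsewhere. By Newton's theorem, the average of $1/|M+y|$ over a sphere $|y|=R$ in $\mathbb R^3$ equals $1/\max\{|M|,R\}$. A standard Gaussian vector in $\mathbb R^3$ has $\mathbb E|Z|^{-1}<1$. Therefore

$$
\mathbb E\bigl[\,|Y_t|^{-1}\mid\mathcal F_t\bigr]\le\min\{|M_t|^{-1},(W\rho_t)^{-1}\}.
$$

It follows that $X_t$ is a nonnegative supermartingale for the filtration $(\mathcal F_{t+1})$, with $\mathbb EX_u\le1/(W\rho_*)$.

In the situation above, $X_t$ reaches $(1-2/T)^T/(T\rho_*)\ge1/(10T\rho_*)$. By the maximal inequality, this has probability at most $10T/W$. A union bound over $u$ gives $10/T^2$. Adding the probabilities excluded in (a), (b) and (c), the flow is balanced with probability $o(1)$. ∎

Define the *value* of $\mu$ by

$$
\mathrm{val}(\mu)=\sup\bigl|\mathbb E[(-1)^x\varphi_{\mathsf P}(y_{\mathsf P})\varphi_{\mathsf B}(y_{\mathsf B})\varphi_{\mathsf C}(y_{\mathsf C})]\bigr|,
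$$

where the supremum is over complex functions with $|\varphi_{\mathsf P}|\le1$, $\mathbb E|\varphi_{\mathsf B}|^2\le1$ and $\mathbb E|\varphi_{\mathsf C}|^2\le1$.

**Lemma 4.** *Let $\delta=\xi^2/(512K^2)=\Theta(T^{-338})$. For all sufficiently large $T$, $\mathrm{val}(\mu)\le1-\delta$.*

*Proof.* Suppose not. We may choose functions with $|\varphi_{\mathsf P}|=1$ and $\mathbb E|\varphi_{\mathsf B}|^2=\mathbb E|\varphi_{\mathsf C}|^2=1$ for which the expectation is real and exceeds $1-\delta$. For a given wiring, put

$$
e(\iota,x)=\bigl|(-1)^x\varphi_{\mathsf P}\varphi_{\mathsf B}-\overline{\varphi_{\mathsf C}}\bigr|,\qquad \mathcal E=\sum_{\iota,x}e(\iota,x).
$$

Then $\mathbb Ee^2\le2\delta$, so $\mathbb E\mathcal E\le2K\sqrt{2\delta}=\xi/8$. Call a wiring *good* if $\mathcal E\le\xi/4$. This has probability at least $1/2$. We construct a flow that is balanced on every good wiring, contradicting Lemma 3.

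*Moduli.* Let $c_0=|\varphi_{\mathsf C}(\emptyset)|$. The tests $(q,\kappa,a,0)$ and $(q,\kappa,a,1)$ give $\mathsf B$ the same view, and the first gives $\mathsf C$ the empty view. In the second test, $|\varphi_{\mathsf C}|$ therefore differs from $c_0$ by at most the sum of the two errors $e$. Taking $L^2$ norms gives $|1-c_0|\le2\sqrt\delta\le1/2$. Thus, on a good wiring, $|\varphi_{\mathsf C}|\ge1/4$ in every test.

*Phases.* Let $\theta_{\mathsf s}=\arg(\varphi_{\mathsf s})/2\pi\in\mathbb R/\mathbb Z$, with $\arg0=0$, and set $\Phi(\iota,x)=x/2+\theta_{\mathsf P}+\theta_{\mathsf B}+\theta_{\mathsf C}$. Two complex numbers $\zeta,\zeta'$ whose arguments differ by $2\pi\Phi$ satisfy $|\zeta-\zeta'|\ge2|\zeta'|\,\|\Phi\|_{\mathbb T}$. On a good wiring we obtain

$$
\|\Phi(\iota,x)\|_{\mathbb T}\le2e(\iota,x). \tag{6}
$$

*The flow.* For a quantity depending on $x$, let $\partial$ denote its value at $x=1$ minus its value at $x=0$. Let $r(p,j)\in(-\frac12,\frac12]$ represent $\partial\theta_{\mathsf C}$ at the view consisting of the single port $(p,j)$, with the view of $p$ in the unmodified wiring. This depends only on the layers before $p$, and it vanishes if $x$ is not visible at $p$. So $r$ is a flow.

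Fix a good wiring and a node $q$. Let $F_\kappa(a)$ be $\partial\theta_{\mathsf B}$ in the test $(q,\kappa,a,0)$, so that $F_\kappa(0)=0$ and $F_\kappa(A)=F_\kappa(|S|)$. Let $\mathcal E_\kappa$ be the part of $\mathcal E$ that comes from the tests $(q,\kappa,\cdot,\cdot)$.

For $a<|S|$, the tests $(q,\kappa,a+1,0)$ and $(q,\kappa,a,1)$ give $\mathsf P$ the same view. Hence, modulo 1,

$$
F_\kappa(a+1)-F_\kappa(a)-r_{a+1}=\partial\Phi(q,\kappa,a+1,0)-\partial\Phi(q,\kappa,a,1), \tag{7}
$$

where $r_{a+1}$ is $\partial\theta_{\mathsf C}$ in the second test.

If $\kappa=0$, the view of $q$ is unchanged, so the numbers $r_{a+1}$ are the weights of the ports of $q$. If $\kappa=1$ and $q$ is not the source, the ports entering $q$ keep their views and contribute their weights. The ports of $q$ then contribute zero, because $q$ has no ancestors in the modified wiring. Summing (7) and using (6) gives

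$$
\|F_0(A)-\mathrm{out}(q)\|_{\mathbb T}\le2\mathcal E_0,\qquad \|F_1(A)-\mathrm{in}(q)\|_{\mathbb T}\le2\mathcal E_1,
$$

the latter for $q$ other than the source.

In the tests $(q,0,A,0)$ and $(q,1,A,0)$, all of $S$ goes to $\mathsf B$, and $q$ is not an ancestor of any node. So $\mathsf P$ has the same view in both, and (6) gives $\|F_0(A)-F_1(A)\|_{\mathbb T}\le2\mathcal E$. Therefore $\|\mathrm{out}(q)-\mathrm{in}(q)\|_{\mathbb T}\le4\mathcal E\le\xi$.

Finally, let $q$ be the source. In the test $(q,0,A,0)$, the view of $\mathsf P$ does not contain $x$, so $\partial\Phi=\frac12+F_0(A)$. This gives $\|\mathrm{out}(q)-\frac12\|_{\mathbb T}\le4\mathcal E\le\xi$. The flow is balanced. ∎

To pass to $m$ gadgets, we need two facts about tensor products. Let $\mathcal H=\bigotimes_{i\in J}\mathcal H_i$, where $|J|\le m$ and each complex Hilbert space $\mathcal H_i$ has dimension at most $d$. Put $L=\ln(2dm)$.

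**Definition 7.** For $\psi\in\mathcal H$, let $\|\psi\|_\pi$ be the maximum of $|\langle\psi,\bigotimes_i\varphi_i\rangle|$ over unit vectors $\varphi_i\in\mathcal H_i$. For $R\subseteq J$, let $\varrho_R$ be the partial trace of $\psi\psi^*$ over the factors outside $R$. Let $\Sigma_i$ exchange the two copies of $\mathcal H_i$ in $\mathcal H\otimes\mathcal H$. Define

$$
\mathrm{sw}(\psi)=\Bigl\langle\psi\otimes\psi,\prod_{i\in J}\frac{I+\Sigma_i}{2}\,(\psi\otimes\psi)\Bigr\rangle=\mathbb E_R\operatorname{tr}\varrho_R^2,
$$

where $R$ is a uniform subset of $J$.

The equality follows by expanding the product. The operator is an orthogonal projection, so $0\le\mathrm{sw}(\psi)\le\|\psi\|^4$.

**Lemma 5.** *If $\|\psi\|\le1$, $1\le k\le m$ and $\mathrm{sw}(\psi)\ge e^{-k}$, then $\|\psi\|_\pi\ge\exp(-9L\sqrt{km})$.*

*Proof.* Put $\lambda=\frac12\sqrt{k/m}$ and $F(\psi)=\mathrm{sw}(\psi)/\|\psi\|^4\le1$. Call the factor $i$ *mixed* if $\operatorname{tr}\varrho_{\{i\}}^2\le(1-\lambda)\|\psi\|^4$.

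Suppose that factor $i$ is mixed and has dimension $d_i$. For a unit vector $\varphi\in\mathcal H_i$, let $\psi_\varphi$ be the contraction of $\psi$ with $\varphi$ in that factor. For uniformly random $\varphi$, we have the standard identity $\mathbb E(\varphi\varphi^*)^{\otimes2}=(I+\Sigma_i)/(d_i(d_i+1))$. It gives

$$
\mathbb E\,\mathrm{sw}(\psi_\varphi)=\frac{2\,\mathrm{sw}(\psi)}{d_i(d_i+1)},\qquad
\mathbb E\|\psi_\varphi\|^4=\frac{\|\psi\|^4+\operatorname{tr}\varrho_{\{i\}}^2}{d_i(d_i+1)}\le\frac{(2-\lambda)\|\psi\|^4}{d_i(d_i+1)} .
$$

Since $2-(1+\lambda/4)(2-\lambda)\ge\lambda/2$, some $\varphi$ satisfies

$$
\mathrm{sw}(\psi_\varphi)\ge(1+\lambda/4)F(\psi)\|\psi_\varphi\|^4+\frac{\lambda}{4d^2}\,\mathrm{sw}(\psi).
$$

Replace $\psi$ by $\psi_\varphi$. This multiplies $F$ by at least $1+\lambda/4$, multiplies $\mathrm{sw}$ by at least $\lambda/(4d^2)$, and does not increase $\|\cdot\|_\pi$.

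Initially $F\ge e^{-k}$. So after at most $5k/\lambda$ such steps we reach a vector $\psi'$ with no mixed factor, and

$$
\|\psi'\|^4\ge\mathrm{sw}(\psi')\ge e^{-k}\bigl(\lambda/(4d^2)\bigr)^{5k/\lambda}.
$$

Each one-factor partial trace of $\psi'/\|\psi'\|$ has largest eigenvalue at least $1-\lambda$. Its eigenvalues therefore have entropy at most $\lambda\ln(ed/\lambda)$.

Expand $\psi'/\|\psi'\|$ in the product of the eigenbases of these partial traces. The squared moduli of the coefficients form a probability distribution whose marginals are these eigenvalue distributions. By subadditivity, its entropy is at most $m\lambda\ln(ed/\lambda)$. So some squared modulus is at least $\exp(-m\lambda\ln(ed/\lambda))$.

Both $\ln(4d^2/\lambda)$ and $\ln(ed/\lambda)$ are at most $3L$. Hence

$$
-\ln\|\psi\|_\pi\le\frac k4+\frac{15kL}{4\lambda}+\frac{3m\lambda L}{2}\le9L\sqrt{km}. \qquad ∎
$$

**Lemma 6.** *Let $g\in\mathcal H$ with $\|g\|\le1$, and let $1\le k\le m$. There are numbers $\varepsilon(R)\ge0$, for $R\subseteq J$, with $\mathbb E_R\,\varepsilon(R)\le e^{-k/4}$ and the following property. For every $R$, and all $h\in\bigotimes_{i\in R}\mathcal H_i$ and $v\in\bigotimes_{i\in J\setminus R}\mathcal H_i$ of norm at most 1,*

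$$
|\langle g,h\otimes v\rangle|\le\exp(9L\sqrt{km})\,\|h\|_\pi+\varepsilon(R).
$$

*Proof.* Let $\nu=\exp(-9L\sqrt{km})$. While the current vector has inner product of modulus at least $\nu$ with a unit product vector, subtract its projection onto that vector. A step with coefficient $c$ decreases the squared norm by $|c|^2\ge\nu^2$. The process therefore ends with

$$
g=\sum_jc_j\varphi^{(j)}+g',\qquad \sum_j|c_j|\le1/\nu,\qquad \|g'\|\le1,\qquad\|g'\|_\pi<\nu,
$$

where the $\varphi^{(j)}$ are unit product vectors. By Lemma 5, $\mathrm{sw}(g')<e^{-k}$.

Let $\varepsilon(R)$ be the largest singular value of $g'$ as a matrix across the cut $(R,J\setminus R)$. Then $\varepsilon(R)^4\le\operatorname{tr}\varrho_R^2$, with $\varrho_R$ formed from $g'$, so $\mathbb E_R\,\varepsilon(R)\le e^{-k/4}$. Finally, $|\langle\varphi^{(j)},h\otimes v\rangle|\le\|h\|_\pi$ and $|\langle g',h\otimes v\rangle|\le\varepsilon(R)$. ∎

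We now combine Lemmas 4 and 6.

**Theorem 1.** *Let $T$ be sufficiently large. For each of the five collectors $\mathsf s$ in Definition 4, let $g_{\mathsf s}$ be a function of its input with $|g_{\mathsf s}|\le1$. Then*

$$
\Bigl|\mathbb E\Bigl[(-1)^{x_1+\dots+x_m}\prod_{\mathsf s}g_{\mathsf s}\Bigr]\Bigr|\le3\exp\Bigl(-\frac{\delta^4m}{10^{12}L^6}\Bigr).
$$

*Proof.* Set $k_2=(\delta/(54L))^2m$ and $k_1=k_2^2/((72L)^2m)$, so that

$$
9L\sqrt{k_2m}=\delta m/6,\qquad 9L\sqrt{k_1m}=k_2/8,\qquad k_1\le k_2/2 .
$$

Since $k_1/4\ge\delta^4m/(10^{12}L^6)$, it suffices to prove the bound $3e^{-k_1/4}$. We may assume $k_1\ge1$.

Condition on the classes. Let $R$, $I_{\mathsf B}$ and $I_{\mathsf C}$ be the sets of gadgets of class $0$, $\mathsf B$ and $\mathsf C$. Put $J_{\mathsf B}=R\cup I_{\mathsf B}$ and $J_{\mathsf C}=R\cup I_{\mathsf C}$.

Outside $J_{\mathsf C}$, the views of $\mathsf C$ are empty. On $J_{\mathsf C}$, they are independent with law $\mu_{\mathsf C}$, the marginal of $y_{\mathsf C}$. So $g_{\mathsf C}$ defines a vector of norm at most 1 in $\bigotimes_{i\in J_{\mathsf C}}L^2(\mu_{\mathsf C})$. This vector depends on $J_{\mathsf C}$ but not on $R$. The same holds for $\mathsf B$.

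The gadgets in $I_{\mathsf C}$ are seen only by $\mathsf C$ and $\mathsf C'$, and $\mathsf C'$ sees no others. The conditional expectation that we must bound is therefore $\mathbb E[g_{\mathsf C}\,h\,v]$, where

$$
h=\mathbb E\bigl[(-1)^{\sum_{i\in J_{\mathsf B}}x_i}g_{\mathsf P}g_{\mathsf B}g_{\mathsf B'}\bigm|(y_{\mathsf C,i})_{i\in R}\bigr],\qquad
v=\mathbb E\bigl[(-1)^{\sum_{i\in I_{\mathsf C}}x_i}g_{\mathsf C'}\bigm|(y_{\mathsf C,i})_{i\in I_{\mathsf C}}\bigr].
$$

Complex conjugation preserves both norms. Lemma 6 with $k=k_1$ thus bounds the modulus of this expectation by

$$
e^{k_2/8}\|h\|_\pi+\varepsilon_{\mathsf C}(R), \tag{8}
$$

where the function $\varepsilon_{\mathsf C}$ depends only on $g_{\mathsf C}$ and $J_{\mathsf C}$.

To bound $\|h\|_\pi$, take a unit product function $\varphi=\prod_{i\in R}\varphi_i(y_{\mathsf C,i})$. By the same factorization, $\mathbb E[h\varphi]=\mathbb E[g_{\mathsf B}\,h'\,v']$, where

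$$
h'=\mathbb E\bigl[(-1)^{\sum_{i\in R}x_i}g_{\mathsf P}\,\varphi\bigm|(y_{\mathsf B,i})_{i\in R}\bigr],\qquad
v'=\mathbb E\bigl[(-1)^{\sum_{i\in I_{\mathsf B}}x_i}g_{\mathsf B'}\bigm|(y_{\mathsf B,i})_{i\in I_{\mathsf B}}\bigr].
$$

Both have norm at most 1. For a unit product function $\varphi'=\prod_{i\in R}\varphi'_i(y_{\mathsf B,i})$, independence and Lemma 4 give

$$
|\mathbb E[h'\varphi']|\le\prod_{i\in R}\mathbb E\Bigl|\mathbb E\bigl[(-1)^{x_i}\varphi_i\varphi_i'\bigm|y_{\mathsf P,i}\bigr]\Bigr|\le(1-\delta)^{|R|}.
$$

So $\|h'\|_\pi\le(1-\delta)^{|R|}$. Apply Lemma 6 to $g_{\mathsf B}$ with $k=k_2$. Its error term does not depend on $\varphi$, so

$$
\|h\|_\pi\le e^{\delta m/6}(1-\delta)^{|R|}+\varepsilon_{\mathsf B}(R). \tag{9}
$$

Now average (8) and (9) over the classes. Given $J_{\mathsf C}$, the set $R$ is a uniform subset of $J_{\mathsf C}$, and likewise for $J_{\mathsf B}$. Also $\mathbb E(1-\delta)^{|R|}=(1-\delta/3)^m\le e^{-\delta m/3}$. The result is at most

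$$
e^{-k_1/4}+e^{k_2/8}\bigl(e^{-\delta m/6}+e^{-k_2/4}\bigr)\le3e^{-k_1/4}. \qquad ∎
$$

We can now prove the lower bound.

**Theorem 2.** *Fix $\gamma\in(0,1]$, and let $n$ be sufficiently large. Let $b\le n^{1-\gamma}$ and $1\le\tau\le n^{\gamma/2000}$. For every protocol as in Assumption 3, there are input bits and a network satisfying Assumptions 1 and 2 for which the following holds. After $\lfloor n^{\gamma/2000}\rfloor$ rounds, node 1 outputs the parity of (1) with probability less than $2/3$.*

*Proof.* Take $T=\lfloor n^{\gamma/2000}\rfloor$ and $m=\lfloor n/T^{51}\rfloor$. For large $n$, the construction fits in $n$ nodes. It satisfies Assumption 1, and it satisfies Assumption 2 by Lemma 1.

Suppose that the protocol succeeds with probability at least $2/3$ on all these networks and inputs. Fix its random bits so that it succeeds with probability at least $2/3$ over the construction. If $o\in\{0,1\}$ is the hub's output, then $\mathbb E(-1)^{o+x_1+\dots+x_m}\ge1/3$. Split this expectation according to the transcript. Lemma 2 and Theorem 1 give

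$$
\frac13\le2^{5(b+1)T}\cdot3\exp\Bigl(-\frac{\delta^4m}{10^{12}L^6}\Bigr). \tag{10}
$$

By (2), and since $\ln n\le T$ for large $n$, we have $L=O(T^{50})$. Together with $\delta=\Theta(T^{-338})$, this yields

$$
\frac{\delta^4m}{L^6}=\Omega\bigl(nT^{-1703}\bigr)=\Omega\bigl(n^{1-\gamma}T^{297}\bigr).
$$

On the other hand, $5(b+1)T=O(n^{1-\gamma}T)$. This contradicts (10) for large $n$. ∎

## 4 Applications

In this section, we apply the argument to three further problems. Throughout, $\gamma\in(0,1]$ is fixed, and protocols must succeed with probability at least $2/3$.

### 4.1 Counting

**Corollary 1.** *Let $n$, $b$ and $\tau$ be as in Theorem 2. Suppose that the network has an unknown size between $n$ and $2n$, with distinct identifiers in $\{1,\dots,2n\}$. Under Assumptions 1–3, computing the size takes more than $n^{\gamma/2000}$ rounds.*

*Proof.* Give every node input 0, and attach a leaf with identifier $n+i$ to source $i$ exactly when $x_i=1$. Definition 5 allows such leaves, so Lemmas 1 and 2 apply. The size is $n+\sum_ix_i$, and the proof of Theorem 2 is unchanged. ∎

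**Remark 2.** The hard networks have $D_b\le15\tau$. Hence the $\mathrm{poly}(D_b,\log n)$ running time of [5] cannot be extended to any range of $\tau$ that includes $\tau=\lceil D_b/15\rceil$.

### 4.2 Average Consensus and Optimization

**Corollary 2.** *Let $n_0=\lfloor\min\{n/2,\,1/(4\epsilon)\}\rfloor$ be sufficiently large, with $b\le n_0^{1-\gamma}$ and $\tau\le n_0^{\gamma/2000}$. Under Assumptions 1–3, estimating the average of $n$ input bits within $\epsilon$ takes more than $n_0^{\gamma/2000}$ rounds.*

*Proof.* Build the network of Theorem 2 on $n_0$ nodes. Attach $w=\lfloor(n-n_0)/m\rfloor$ leaves with input $x_i$ to source $i$, and attach the remaining nodes to the hub with input 0. The average is $(w+1)\sum_ix_i/n$, and $(w+1)/n>1/(2n_0)\ge2\epsilon$. So an estimate within $\epsilon$ determines $\sum_ix_i$, and the proof of Theorem 2 applies. ∎

**Remark 3.** The average is the minimizer of $\sum_i\frac12(z-x_i)^2$. Take $\tau=1$ and $\epsilon=1/n$ in Corollary 2. It follows that no decentralized optimization method with $n^{1-\gamma}$-bit messages reaches accuracy $\epsilon$ in $\mathrm{poly}(D,\log n,\log(1/\epsilon))$ rounds, even for condition number 1.

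### 4.3 Directed Networks with Known Out-Degrees

Consider a static strongly connected digraph. Each node knows its in-neighbors and its out-degree, and may send a different message on each outgoing arc. It does not know the identities of its out-neighbors.

**Corollary 3.** *For large $n$ and $b\le n^{1-\gamma}$, computing the parity of (1) in this model takes more than $n^{\gamma/2000}$ rounds, even on digraphs of diameter at most 5.*

*Proof.* Use the gadgets and collectors of Definition 4 without bridges. Represent each port by a relay node, with an arc from the port's node to the relay and an arc from the relay to the port's head. Add arcs from the hub to all nodes, and from the collectors and any unused nodes to the hub.

Every node is within four arcs of the hub, so the diameter is at most 5. The out-degrees do not depend on the instances or their classes. No information passes backward along an arc, so Lemma 2 holds with the same induction. The proof of Theorem 2 then applies. ∎

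## 5 Conclusion

We have shown that, unless messages have $n^{1-o(1)}$ bits, exact summation and counting take polynomially many rounds on time-varying undirected networks of constant diameter. Identifiers, randomness and two-way links do not remove this cost, and neither does knowledge of out-degrees in static directed networks.

The exponent we obtain is very small, and the true one remains open. Our networks also have large degrees, so it would be interesting to treat bounded-degree graphs. A further question is where, between $\tau\approx D_b$ and $\tau\approx D_b^2\log^2n$, summation in $\mathrm{poly}(D_b,\log n)$ rounds becomes possible.

## References

[1] A. Nedić, A. Olshevsky and M. G. Rabbat, "Network topology and communication-computation tradeoffs in decentralized optimization," *Proceedings of the IEEE*, 2018.

[2] F. Kuhn, N. Lynch and R. Oshman, "Distributed computation in dynamic networks," *STOC*, 2010.

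[3] A. Nedić, A. Olshevsky, A. Ozdaglar and J. N. Tsitsiklis, "On distributed averaging algorithms and quantization effects," *IEEE Transactions on Automatic Control*, 2009.

[4] D. Mosk-Aoyama and D. Shah, "Fast distributed algorithms for computing separable functions," *IEEE Transactions on Information Theory*, 2008.

[5] I. Jahja and H. Yu, "Sublinear algorithms in T-interval dynamic networks," *SPAA*, 2020.

[6] R. Hou, I. Jahja, Y. Sun, J. Wu and H. Yu, "Achieving sublinear complexity under constant T in T-interval dynamic networks," *SPAA*, 2022.

[7] C. Dutta, G. Pandurangan, R. Rajaraman, Z. Sun and E. Viola, "On the complexity of information spreading in dynamic networks," *SODA*, 2013.

[8] A. Olshevsky and J. N. Tsitsiklis, "A lower bound for distributed averaging algorithms on the line graph," *IEEE Transactions on Automatic Control*, 2011.

[9] G. A. Di Luna and R. Baldoni, "Investigating the cost of anonymity on dynamic networks," arXiv:1505.03509, 2015.

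[10] H. Yu, Y. Zhao and I. Jahja, "The cost of unknown diameter in dynamic networks," *Journal of the ACM*, 2018.

[11] B. Chen, H. Yu, Y. Zhao and P. B. Gibbons, "The cost of fault tolerance in multi-party communication complexity," *Journal of the ACM*, 2014.

[12] F. Kuhn and R. Oshman, "The complexity of data aggregation in directed networks," *DISC*, 2011.

[13] D. Kempe, A. Dobra and J. Gehrke, "Gossip-based computation of aggregate information," *FOCS*, 2003.

[14] C. Xi, V. S. Mai, R. Xin, E. H. Abed and U. A. Khan, "Linear convergence in optimization over directed graphs with row-stochastic matrices," *IEEE Transactions on Automatic Control*, 2018.

[15] L. Liang, Y. Song and K. Yuan, "Decentralized optimization over time-varying row-stochastic digraphs," arXiv:2512.24483.

[16] A. W. Harrow and A. Montanaro, "Testing product states, quantum Merlin-Arthur games and tensor optimization," *Journal of the ACM*, 2013.

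[17] A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, "On approximability of satisfiable k-CSPs: VI," arXiv:2411.15133, 2024.

[18] F. G. S. L. Brandão and A. W. Harrow, "Product-state approximations to quantum states," *Communications in Mathematical Physics*, 2016.
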